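\documentclass[a4paper,UKenglish,cleveref,autoref]{lipics-v2021}
\usepackage{amsmath,amssymb}
\newcommand{\Ot}{\tilde O}
\newcommand{\VD}{\mathrm{VD}}
\newcommand{\para}[1]{\subparagraph*{#1}}
\title{Exact Dynamic Distances in Planar Digraphs in $\Ot(n^{3/5})$ Time via Decremental Voronoi Diagrams}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\titlerunning{Exact Dynamic Distances in Planar Digraphs}
\authorrunning{Claude}
\Copyright{Claude}
\ccsdesc[500]{Theory of computation~Dynamic graph algorithms}
\keywords{Planar graphs, dynamic distance oracles, Voronoi diagrams}
\nolinenumbers
\hideLIPIcs

\begin{document}
\maketitle

\begin{abstract}
The dense distance graphs of Fakcharoenphol and Rao [FOCS'01] support edge-weight updates and exact distance queries in a planar digraph in $\Ot(n^{2/3})$ time each. It has been open since then whether an online algorithm can lower this exponent. We show that it can, for arbitrary non-negative real weights.
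\begin{itemize}
\item We give a deterministic oracle with $\Ot(n^{3/5})$ worst-case query time that processes any $m$ updates in $\Ot(n^{6/5}+m\cdot n^{3/5})$ total time.
\item More generally, for every $r\le n$ we get query time $\Ot(n/\sqrt r)$ with amortized update time $\Ot(r^{3/4})$. The previous update time for this query time was $\Ot(r)$.
\end{itemize}
We build on an idea that Abboud, Mozes and Weimann [ESA'23] used for replacement diameter: after an edge deletion, repair each Voronoi diagram only at the sites whose shortest paths used that edge. To apply it to a long sequence of updates, we keep only sites that cannot be affected in large numbers at once, and we build the diagrams over a few frozen copies of the graph. The distances that no frozen copy predicts are shown to form rank-one squares of small total side length.
\end{abstract}

\section{Introduction}

A \emph{dynamic distance oracle} stores a graph whose edge weights change over time and reports the current distance between any two given vertices. For planar graphs the benchmark was set in 2001 by Fakcharoenphol and Rao~\cite{FR06}, who achieved $\Ot(n^{2/3})$ time per update and per query. Their oracle divides the graph into pieces of size $r$ and keeps for each piece its \emph{dense distance graph} (DDG), the matrix of distances between its boundary vertices. A query searches all DDGs in $\Ot(n/\sqrt r)$ time. An update recomputes one DDG in $\Ot(r)$ time.

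Later work removed logarithmic factors and allowed more kinds of updates~\cite{K05,INSW11,KMNS17,GK18,CMT19}, but left the exponent unchanged. The conditional lower bound of Abboud and Dahlgaard~\cite{AD16} is only $n^{1/2-o(1)}$. Faster algorithms exist for easier tasks, such as approximate distances~\cite{FGPP24} and reachability~\cite{KW26}. The closest work is that of Das, Probst Gutenberg and Wulff-Nilsen~\cite{DGW22}. They obtain $\Ot(\sqrt n)$ time for exact distances if all updates are known in advance, or if weights only decrease. This leaves the original question: \emph{can an online algorithm beat $n^{2/3}$ by a polynomial factor?}

\subsection{Dynamic Planar Distances}

We use the model of~\cite{FR06,DGW22}. The input is a planar digraph on $n$ vertices with weights in $[0,\infty]$. An update sets the weight of one edge to any value in $[0,\infty]$, so edges can also be deleted and restored. Weights are only added, subtracted and compared. Our main result answers the question positively.

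\begin{theorem}[Dynamic Distances]\label{thm:main}
There is a deterministic online exact distance oracle for planar digraphs that uses $\Ot(n)$ space, answers each query in $\Ot(n^{3/5})$ time, and spends $\Ot(n^{6/5}+m\cdot n^{3/5})$ total time on preprocessing and any $m$ updates.
\end{theorem}

This is the case $r=n^{4/5}$ of a tradeoff. At its other end, queries take $\Ot(\sqrt n)$ time and updates take $\Ot(n^{3/4})$ amortized time.

\begin{theorem}[Tradeoff]\label{thm:tradeoff}
For every $9\le r\le n$ there is such an oracle with $\Ot(n)$ space, $\Ot(n/\sqrt r)$ query time, and $\Ot(n\cdot r^{1/4}+m\cdot r^{3/4})$ total time for preprocessing and any $m$ updates.
\end{theorem}

We do not close the gap to $n^{1/2}$. Also, unlike some of the $\Ot(n^{2/3})$ oracles, ours has only amortized update bounds and cannot insert edges that are absent from the initial graph.

\subsection{Repairing Voronoi Diagrams}

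Voronoi diagrams entered planar graph algorithms with Cabello's diameter algorithm~\cite{Cabello}. Suppose the boundary vertices of a piece, the \emph{sites}, are weighted by their distances from a source $x$. The Voronoi diagram of $x$ then tells through which site $x$ reaches each target. Abboud, Mozes and Weimann~\cite[Section~5]{AMW23} observed that this diagram need not be rebuilt when an edge outside the piece fails. It suffices to repair it at the \emph{affected} sites, whose shortest paths from $x$ used the edge, and to charge the work to the affected source--site pairs. They applied this to single failures in unweighted graphs, where a pair is affected by at most as many edges as the diameter.

We use their principle to maintain a DDG with $b$ boundary vertices in $\Ot(b^{3/2})$ amortized time, although it has $b^2$ entries. There are two obstacles.

\para{One edge may affect all pairs.}
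We cut the sources into slabs of $\sqrt b$ consecutive ones. Sites that a slab reaches through a common vertex form a group. There are few large groups, and we handle them from scratch. Only the sites of small groups enter the diagrams, so an update causes just $\Ot(b^{3/2})$ repairs (\cref{sec:voronoi}).

\para{The edge may lie inside the piece.}
Such an update changes the metric of all diagrams at once. We therefore build the diagrams over $O(\log n)$ frozen \emph{snapshots}, which omit the recently updated edges for different meanings of ``recently''. We tile the current DDG by squares that either agree with a snapshot or have rank one in the $(\min,+)$ sense. Our main structural result is that the tiles have amortized total side length $\Ot(b^{3/2})$ (\cref{sec:tiling}). Planarity then lets all sources share a few scans of the tiles.

\para{Other borrowed ideas.}
Demetrescu and Italiano~\cite{DI04} bound the number of objects created by weight increases through the number destroyed. Thorup~\cite{T04} combines this with decremental graphs of geometrically growing ages. We apply both ideas to squares of a matrix. Storing only paths of low congestion is known from general graphs~\cite{PW20}. Inferring the paths of a slab from those of its two ends underlies the algorithm of~\cite{DKPW22}. A reduction from the fully dynamic to the decremental problem appears in~\cite{DGW22}. Standard tools are credited where they are used.

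\section{Preliminaries}\label{sec:prelim}

\para{The graph.}
We add edges of infinite weight to connect the graph, and replace each vertex by a path of zero-weight edges. We may thus assume that $G$ is a simple connected plane graph of maximum degree three, in which each edge has two \emph{darts}, one per direction, each with its own weight. We fix a straight-line drawing~\cite{S90} and subdivide each edge at its midpoint. The midpoints are \emph{ports} and the other vertices are \emph{nodes}. Each weight is put on one half of its dart, so an update changes one dart.

We make shortest paths unique as in~\cite{EFL18}. Using a spanning tree of the dual, give each dart $e$ an integer $\zeta(e)$, opposite to that of its reverse, so that the counterclockwise sum around each bounded face is $1$. The sum around any simple cycle is then nonzero. A dart of weight $w$ gets the \emph{length} $(0,w,1,\zeta(e))$ if $w<\infty$, and $(1,0,1,\zeta(e))$ otherwise. Lengths are compared lexicographically. They are positive, and the original distance can be read from the first two coordinates. Two distinct shortest paths with the same ends would contain internally disjoint subpaths with the same ends and equal lengths. These would form a simple cycle of $\zeta$-sum zero. Hence shortest paths are unique in every subgraph and for all weights.

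\para{Pieces.}
A \emph{piece} $P$ is a connected subgraph formed by a set of $|P|$ nodes and all their incident edges. Its \emph{boundary} $\partial P$ is the set of ports that are leaves of $P$. A \emph{hole} is a face of $P$ that contains boundary ports, and we identify it with the cyclic list of these ports. We write $d_P$ for distances inside $P$. The DDG of $P$ is the restriction of $d_P$ to $\partial P\times\partial P$. We use a variant of the usual recursive decomposition~\cite{FR06}.

\begin{lemma}\label{lem:decomp}
In $\Ot(n)$ time we can build a binary tree of pieces of depth $O(\log n)$, with root $G$ and single-node leaves, in which the children of a piece partition its nodes. Every piece $P$ has $O(\log n)$ holes, and its descendants $Q$ at any one depth satisfy $\sum_Q|\partial Q|^2=O(|P|+|\partial P|^2)$.
\end{lemma}
\begin{proof}
Give the nodes of a piece masses that sum to $1$ and are each at most $1/4$. We claim that removing $O(\sqrt{|P|})$ edges splits the nodes into two connected sets of mass at most $3/4$ each. We ignore the ports for this claim. If no bridge gives such a split, then some bridgeless component $K$ has mass less than $1/4$ behind each incident bridge. As degrees are at most three, $K$ is not a single node, it is 2-connected, and each of its nodes has at most one bridge. Move the mass behind each bridge to its end in $K$. The dual of $K$ is 2-connected, and its faces have size at most three and mass at most $1/2$. By Miller's theorem~\cite{M86}, such a graph has a simple cycle of length $O(\sqrt{|K|})$ with mass at most $2/3$ on each side, which can be found in linear time. Both sides of a simple dual cycle are connected, so the claim follows.

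We balance nodes at even depths and boundary ports at odd depths. If $|\partial P|<12$ we balance nodes in either case, and if $|P|<4$ we take any split into connected parts. The sibling of a piece lies in one of its faces, so each split adds at most one hole. Suppose the children inherit $\beta_1$ and $\beta_2$ boundary ports. Their squared boundary sizes then sum to at most $1.1(\beta_1^2+\beta_2^2)+O(|P|)$. When ports are balanced, $\beta_1^2+\beta_2^2\le\frac58|\partial P|^2$. So over two levels the sum of squares is multiplied by at most $1.1^2\cdot\frac58<1$ and grows by a term linear in the number of nodes.
\end{proof}

A \emph{region} is a maximal piece with $|P|\le r$ and $|\partial P|^2\le r$. At each depth $O(n/r)$ pieces violate these conditions, so there are $\Ot(n/r)$ regions. Let $b=\sqrt r$, and let $s$ be a power of two with $s=\Theta(\sqrt b)$.

The \emph{sites} of a non-leaf piece $P$ are the boundary ports of its two children. They include $\partial P$. Inside a region each piece has $O(b)$ sites, and the squares of the numbers of sites sum to $\Ot(r)$. A shortest path in $P$ from a site $x$ to a site $z\neq x$ splits uniquely into \emph{arcs}, each a shortest path between boundary ports of one child. The start of its last arc is the \emph{parent} of $z$ for $x$.

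\section{Shortest Paths From a Hole}\label{sec:holes}

This section collects the consequences of planarity that we need. Throughout, $P$ is a piece with fixed weights, $d=d_P$, and $X$ is a hole of $P$ whose ports we call \emph{sources}.

\subsection{Intervals and Orders}

\begin{lemma}\label{lem:interval}
Let $v,v'$ be vertices and $f(x)=d(x,v)-d(x,v')$. For every $\alpha$, the sets $\{x\in X:f(x)<\alpha\}$ and $\{x\in X:f(x)\le\alpha\}$ are cyclic intervals. In particular, for any vertex $z$, the sources whose shortest paths to $z$ visit $v$ form a cyclic interval.
\end{lemma}
\begin{proof}
Define $f$ on all vertices. It does not increase along shortest paths to $v$, and does not decrease along shortest paths to $v'$. So each sublevel set and its complement are connected, and they cannot alternate on a face. The path from $x$ to $z$ visits $v$ exactly when $d(x,z)-d(x,v)\ge d(v,z)$.
\end{proof}

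Fix a port $z$ of $P$. The shortest paths from $\partial P$ to $z$ form a tree in which all boundary ports are leaves. A clockwise walk around this tree meets the ports of each hole in cyclic order, in a direction that does not depend on the tree. We list every hole in this direction, from a fixed first port.

Suppose distinct boundary ports $a,a'$ reach $z$ by the same last edge. We write $a\prec_z a'$ if the walk, started at $z$, meets $a$ first. The first common vertex of their paths is their \emph{merge vertex}. An interval $[x,x']$ of the list $X$ is \emph{clear} for $z$ if $x$ and $x'$ reach $z$ by the same last edge and $x\prec_z x'$. Equivalently, the walk from $x$ to $x'$ does not touch $z$. The whole walk touches $z$ at most twice, which gives the following.

\begin{observation}\label{obs:clear}
If $[x,x']$ is clear for $z$, then all its sources lie between $x$ and $x'$ in $\prec_z$, and their paths to $z$ visit the merge vertex of $x$ and $x'$. Among intervals with disjoint interiors, each having at least two sources, at most two are not clear for $z$.
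\end{observation}

Our algorithm never sees these trees. The next two lemmas recover what it needs from numbers attached to paths.

\begin{lemma}\label{lem:merge}
Let $[a,a']$ be clear for both $z$ and $y$, and let $d(a,z)-d(a',z)=d(a,y)-d(a',y)$. Then $a$ and $a'$ have the same merge vertex for $z$ and for $y$.
\end{lemma}
\begin{proof}
Let $\alpha,\alpha'$ be the paths from $a,a'$ to the first merge vertex $u$, and let $\beta,\beta'$ be the paths to the second merge vertex $w$. The hypothesis says that $|\alpha|+|\beta'|=|\beta|+|\alpha'|$. Suppose $\alpha$ meets $\beta'$. Exchanging their suffixes gives walks from $a$ to $w$ and from $a'$ to $u$ of total length $|\beta|+|\alpha'|$. By uniqueness these are $\beta$ and $\alpha'$. So the meeting vertex is on all four paths, and it equals both $u$ and $w$. The case that $\alpha'$ meets $\beta$ is symmetric. In the remaining case, delete the common prefix of $\alpha,\beta$ and that of $\alpha',\beta'$. What is left is a simple cycle of $\zeta$-sum zero, which is impossible.
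\end{proof}

For every piece and every two of its holes, fix a curve between them that follows a simple path in the dual of the piece. The \emph{tag} of a path in $P$ consists of its signed crossing numbers with the curves of $P$ and of its ancestors, together with its total turning angle $\theta$ in the drawing.\footnote{The angle is stored exactly, by the first and last edge and the signed number of times that the direction sweeps past a fixed reference direction.} A tag has $\Ot(1)$ size. When a path is split at a port, its tag is the sum of the tags of the two parts. From now on, every computed distance between ports carries the tag of its path.

\begin{lemma}\label{lem:order}
After $\Ot(|P|)$ preprocessing that does not depend on the weights, the following takes $\Ot(1)$ time. Given the tags of the paths from $a,a'\in\partial P$ to $z$, which have the same last edge, decide whether $a\prec_z a'$.
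\end{lemma}
\begin{proof}
Let $\alpha,\alpha'$ be the two paths and $u$ their merge vertex. Fix a simple curve $\gamma$ from $a'$ to $a$ that stays inside their holes, except that it follows the fixed curve between the holes if they differ. Consider the closed curve that follows $\alpha$ to $u$, returns along $\alpha'$ to $a'$, and then follows $\gamma$. Its number of self-crossings has the parity of the total number of crossings of $\gamma$ with $\alpha$ and $\alpha'$, since the common suffix is counted twice. The tags give this parity.

Let $t,t'\in(-\pi,\pi)$ be the turns of $\alpha,\alpha'$ at $u$. The order of $a$ and $a'$ is determined by which is larger. At $u$ the closed curve turns by $t-t'+\pi$ if $t<t'$, and by $t-t'-\pi$ otherwise. Its total turning is therefore $\theta(\alpha)-\theta(\alpha')\pm\pi+c(a,a')$, where $c(a,a')$ does not depend on the paths.

By Whitney's theorem~\cite{W37}, the total turning of a closed curve divided by $2\pi$, plus its number of transversal self-crossings, is odd. Only one of the two signs satisfies this, so it suffices to know $c(a,a')$ modulo $4\pi$. The same equation yields this value from any one pair of merging paths whose order is known. We use the paths of a fixed spanning tree of $P$, rooted at an auxiliary pendant edge, and precompute their tags and their order.
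\end{proof}

\subsection{Monge Submatrices and Voronoi Diagrams}

A matrix $M$ is \emph{Monge} if $M(i,j)+M(i',j')\le M(i,j')+M(i',j)$ for all $i<i'$ and $j<j'$. It is \emph{flat} if equality always holds, that is, if any two of its columns differ by a constant. Part~(a) below is essentially known~\cite{FR06,MW10}. Part~(b) drives the analysis in \cref{sec:tiling}.

\begin{lemma}\label{lem:monge}
\begin{enumerate}[(a)]
\item Given $\Ot(1)$-time access to the entries of the DDG of $P$, we can cover its off-diagonal entries by Monge submatrices in $\Ot(|\partial P|)$ time. The rows of each submatrix lie on one hole in cyclic order, and each port belongs to $\Ot(1)$ submatrices.
\item Let $X,Y$ be holes, partitioned into $h$ intervals in total, and let $v$ be a vertex. Among the resulting rectangles of $X\times Y$, only $O(h)$ are not flat and contain a pair whose shortest path visits $v$.
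\end{enumerate}
\end{lemma}
\begin{proof}
First let $X\ne Y$, with $|X|=p$ and $|Y|=q$. Remove a disc from each of the two holes and extend the ports to the discs. Cut the resulting annulus along the fixed curve $\gamma$ between the holes, and glue infinitely many copies into a strip. The copies of $X$ and of $Y$ lie on its two sides. Number both by the integers in the same direction, so that one copy has the numbers $0,\dots,p-1$ and $0,\dots,q-1$. Let $\omega(i,j)$ be the signed crossing number of the shortest $i$-to-$j$ path with $\gamma$. This path lifts to a path from $i$ to $j+q\,\omega(i,j)$.

A lift of a tree that spans $Y$ contains one copy of each port of $Y$, and these copies have consecutive numbers. Indeed, if it contained $j$ and $j'>j+q$, it would alternate with its translate, from which it is disjoint. The same holds for $X$. Applying this to shortest path trees shows that $\omega$ is non-increasing along each row and non-decreasing along each column, and changes by at most one in each. So $\omega$ takes at most three values. Applying it to the tree into $v$ shows that the lifted paths from $0,\dots,p-1$ use at most two copies of $v$.

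Let $\tilde d$ be the distance in a finite connected part of the lifted graph, large enough to contain these paths and all ports between their ends. The matrix of $\tilde d$ between the two sides is Monge, because for $i<i'$ and $j<j'$ the paths from $i$ to $j'$ and from $i'$ to $j$ meet. Moreover, $\tilde d(i,j+q\,\omega(i,j))=d(i,j)$.

For (a), the lifted columns of row $i$ form an interval inside a fixed range of length $3q$. We find it by binary search on the tags and split it into $O(\log n)$ dyadic intervals. Each dyadic interval, with the rows that use it, is one submatrix.

For (b), set aside the $O(h)$ rectangles that have a side cut by $\gamma$. Since $\omega$ is monotone and takes at most three values, it is constant on all but $O(h)$ of the others. Consider the rectangles of constant $\omega$ that contain a pair whose path visits $v$, and fix one such pair in each. Classify these rectangles by $\omega$, by the copy of $v$ on the lifted path, and by their diagonal in the grid of rectangles. There are $O(h)$ classes. Let $(i,j)$ and $(i',j')$, with $i<i'$ and $j<j'$, be the lifted pairs of the first and last rectangles of a class. Their paths meet, so
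\[\tilde d(i,j')+\tilde d(i',j)\le\tilde d(i,j)+\tilde d(i',j').\]
The reverse inequality is the sum of the Monge inequalities of all contiguous $2\times2$ submatrices of $[i,i']\times[j,j']$. All of them are thus equalities, and all other rectangles of the class are flat.

Now let $X=Y$, and reverse the order of the columns. A submatrix is Monge whenever its rows all precede its columns in the list $X$, or all follow them. For (a), split the columns before each row, and separately those after it, into dyadic intervals. For (b), set aside the $O(h)$ rectangles whose two intervals overlap. Classify the others by which interval comes first and by diagonal. The rectangles of a class are nested pairs of intervals, so they lie in one Monge submatrix, and the same argument applies.
\end{proof}

We call a DDG \emph{available} if we have $\Ot(1)$-time access to its entries and the cover of \cref{lem:monge}(a). We need Voronoi diagrams only on the boundary of a piece, where a tree in the style of Overmars and van Leeuwen~\cite{OL81} represents them. The second part of the next lemma is the search of~\cite{FR06}, in a form that needs no preprocessing.

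\begin{lemma}\label{lem:vd}
\begin{enumerate}[(a)]
\item Over an available DDG of a piece $Q$ we can maintain a \emph{Voronoi diagram}: a set $S\subseteq\partial Q$ with additive weights $w(\cdot)$, initially empty, under insertions and deletions. Given $z\in\partial Q$ and an interval $I$ of a hole, it returns the $k\in (S\cap I)\setminus\{z\}$ that minimizes $w(k)+d_Q(k,z)$. Each operation takes $\Ot(1)$ time.
\item Consider available DDGs such that each port belongs to $\Ot(1)$ of them, and a set $U$ of ports with initial labels. Dijkstra's algorithm on the subgraph induced by $U$, or on its reverse, takes $\Ot(|U|)$ time.
\end{enumerate}
\end{lemma}
\begin{proof}
For each Monge submatrix keep a binary tree on its rows, allocating only the tree nodes above rows of $S$. By the Monge property, the columns in which the right child of a tree node strictly beats the left child form a suffix. The tree node stores the start of this suffix. The best row below a tree node is then found by one descent, and an interval of rows consists of $O(\log n)$ tree nodes. An update recomputes the thresholds along one path, bottom-up, by binary search. This proves (a), and it also works for the transposed matrices.

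Eppstein~\cite{E95} showed that the minimum of any function on $A\times B$ can be maintained under updates to $A$ and $B$ with $O(\log^2n)$ amortized operations on dynamic nearest-neighbor structures for $A$ and $B$. Apply this to each Monge submatrix, with $A$ the scanned ports weighted by their labels, and $B$ the unscanned ports of $U$. A heap of these minima and of the initial labels gives the next port to scan.
\end{proof}

The \emph{cone} of a vertex $v$ in $P$ consists of a leaf below $P$ that contains $v$, and of the siblings of all pieces on the path from that leaf up to, but excluding, $P$. These pieces partition the nodes of $P$, and their boundaries contain all sites of $P$. Suppose $P$ lies in a region and the DDGs of its proper descendants are available. A search on the cone then gives the distances from a port $v$ to all sites of $P$, and from all sites to $v$, in $\Ot(b)$ time.

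\subsection{Columns}

The \emph{column} of a vertex $v$ is the vector $(d(x,v))_{x\in X}$. The first source, every $s$-th source after it, and the last source are \emph{anchors}. The sources from one anchor to the next, inclusive, form a \emph{slab}. If $|X|=1$, there is one slab and we regard it as never clear.

We give names to the dyadic intervals of the sequence of consecutive differences of a column, so that equal contents get equal names~\cite{KMR72}. The name of an interval is found in a dictionary from the names of its halves. There is one dictionary for each $(P,X)$, shared by all weight functions. Naming a slab takes time near-linear in its size, and adding a constant to a slab does not change its names. So a column can be assembled in $\Ot(|X|/s+1)$ time from pointers to named slabs and one offset per slab. Each of the following takes $\Ot(1)$ time: reading an entry, testing whether two columns differ by a constant on an interval, and finding the next position at which their difference changes.

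\begin{lemma}\label{lem:envelope}
Given two columns for the same weights, the intervals of \cref{lem:interval} can be found in $\Ot(1)$ time. Given $\ell$ such columns, each shifted by a constant and restricted to a cyclic interval, their lower envelope can be built in $\Ot(\ell)$ time and then evaluated in $\Ot(1)$ time.
\end{lemma}
\begin{proof}
Let $f$ be the difference of the two columns, and assume it is not constant. By \cref{lem:interval}, its nonzero steps form one rising and one falling run in cyclic order. Find a nonzero step, say a rise just after $x_0$. Going around from there, the condition ``$f(x)>f(x_0)$ and the next nonzero step is a rise'' holds until the maximum is reached, and never again. Binary search thus finds a maximum. The next nonzero step is a fall, from which we find a minimum symmetrically. Between these two positions $f$ is monotone in both directions, so binary search finds any sublevel set.

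For the envelope, break ties by index and split each cyclic interval into at most two ordinary ones. Any two of the functions exchange order at most twice. Each envelope is therefore a Davenport--Schinzel sequence of order four, which has $\Ot(\ell)$ length~\cite{SA95}. We compute it by divide and conquer.
\end{proof}

\section{Snapshots and Tilings}\label{sec:tiling}

In this section and the next we fix a region and count only the updates inside it. Let $m$ be their number. Our goal here is to describe the changing DDGs by a few frozen ones and a small remainder.

\para{Snapshots.}
A \emph{phase} consists of $s$ consecutive updates. Let $J=\log_2 s$. For $0\le j\le J$, cut the sequence of phases into \emph{$j$-epochs} of $2^j$ phases each. Let $L_j$ be the current weight function, except that every dart updated during the current $j$-epoch has infinite weight. We use two facts.
\begin{itemize}
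\item Within a $j$-epoch, an update changes $L_j$ only by raising the updated dart to infinity.
\item We have $L_j\le L_{j+1}$, and they differ only on darts updated in the previous $j$-epoch.
\end{itemize}
We call $L_0$ the \emph{base} weights. \emph{Snapshot $j$} is $L_j$ as it was at the start of the current phase. At that moment we compute, for every snapshot and every piece in the region, the DDG and its columns. We do so bottom-up, with one search from each boundary port, in $\Ot(r)$ total time.

\para{The tiling.}
Let $Q$ be a proper descendant of the region, and suppose we have the columns of its boundary ports under the base weights. For each ordered pair of holes we tile the corresponding matrix of base distances by a quadtree. Start with one square whose side is a power of two, truncated to the matrix, and treat each square as follows.
\begin{enumerate}
\item If it contains a pair $(z,z)$, split it into four, or drop it if its side is $1$.
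\item Otherwise, if for some $j$ all its entries equal those of snapshot $j$, make it an \emph{old tile}.
\item Otherwise, if it is flat, make it a \emph{flat tile}.
\item Otherwise, split it into four.
\end{enumerate}
Each test takes $\Ot(1)$ time per column. So the tiling takes $\Ot(\Lambda(Q))$ time, where $\Lambda(Q)$ is the total side length of all the squares examined. In particular, if $\ell(z)$ tiles meet the column of $z$, then $\sum_z\ell(z)\le\Lambda(Q)$.

\begin{lemma}\label{lem:tiling}
Suppose that after each update we tile both children of every non-leaf piece of the region that contains the updated dart. The sum of $\Lambda$ over all these tilings is $\Ot(s\cdot(r+mb))$.
\end{lemma}
\begin{proof}
The initial squares and the children of squares split by the first rule contribute $\Ot(b)$ per tiling. It remains to bound the total side length of the squares split by the last rule.

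Fix a $j$-epoch and a quadtree square of some piece $Q$. A \emph{$j$-version} of the square is a maximal time interval of the epoch during which its entries under $L_j$ do not change. Weights only increase and shortest paths are unique, so its paths do not change either.

When the last rule splits a square, let $j$ be the largest index for which its entries under $L_j$ equal those under $L_0$. We charge the split to the current $j$-version. This version has three properties. It is not flat. It began in the current phase, since it differs from snapshot $j$. Finally, if $j<J$ then its entries differ under $L_{j+1}$, so one of its paths uses a dart that was updated in the previous $j$-epoch. By the second property, a version is charged at most $s$ times.

We now sum the side lengths of the charged versions. By \cref{lem:monge}(b), for any weights, any vertex $v$ and any side length $h$, only $\Ot(|\partial Q|/h+1)$ squares of $Q$ are not flat and have a path through $v$. Over all $h$ and all $O(\log n)$ pieces containing $v$, such squares have total side length $\Ot(b)$.

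A version that is ended by an update has a path through the port of the updated dart. These versions thus contribute $\Ot(b)$ per update and per index $j$. The other versions are all present at the end of the epoch, or at the end of the update sequence. For $j<J$, each of them has a path through the port of a dart updated in the previous $j$-epoch, so they contribute $\Ot(b)$ per update of that epoch. For $j=J$ we count all squares of all pieces, whose side lengths sum to $\Ot(r)$. A $J$-epoch has $s^2=\Theta(b)$ updates, so this adds $\Ot(r+mb)$ in total.
\end{proof}

\section{Decremental Voronoi Diagrams}\label{sec:voronoi}

Here we maintain the DDGs under the base weights, and all distances in this section refer to $L_0$.

\begin{lemma}\label{lem:base}
We can keep the base DDGs of all pieces in a region available, together with their columns, in $\Ot(r)$ space and $\Ot(r^{5/4}+m\cdot r^{3/4})$ total time.
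\end{lemma}

Leaves have constant size. For each non-leaf piece $P$ and each hole $X$ of $P$, we maintain the columns of \emph{all} sites of $P$. This gives access to the DDG of $P$, and \cref{lem:monge}(a) then makes it available. Fix $P$ and $X$, write $d=d_P$, and let $N=O(b)$ be the number of sites. Note that $N/s=O(s)$.

\subsection{What Is Stored}

A \emph{segment} $(i,z)$ is the part of the column of site $z$ that lies in slab $i$, with its tags. Let $a_i,a_i'$ be the anchors of slab $i$. The segment is \emph{clear} if $[a_i,a_i']$ is clear for $z$. We partition the clear segments of slab $i$ into \emph{groups} by the value $d(a_i,z)-d(a_i',z)$. A group and its segments are \emph{heavy} if the group has at least $s$ members.

If $(i,z)$ and $(i,y)$ are in the same group, then by \cref{lem:merge,obs:clear} all paths from slab $i$ to $z$ and to $y$ visit the same merge vertex. This vertex has degree three, so these paths also share the next port. Hence
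\begin{equation}\label{eq:infer}
d(x,z)=d(x,y)+d(a_i,z)-d(a_i,y)\qquad\text{for every $x$ in slab $i$,}
\end{equation}
and the same identity holds for the tags.

We keep the invariant that every segment is heavy or is \emph{stored} explicitly, possibly both. For each slab $i$, source $x$ in it, child $Q$ of $P$, and snapshot $j$, we keep a Voronoi diagram $\VD(i,x,Q,j)$ over the DDG of $Q$ in snapshot $j$. Its sites are the ports $k\in\partial Q$ for which $(i,k)$ is stored, with additive weights $d(x,k)$. Storing or discarding a segment takes time near-linear in its size. At the start of a phase we clear all stored segments, diagrams and dictionaries, compute the snapshots, and \emph{refresh} all pieces bottom-up as described in \cref{sec:refresh}.

\para{An update.}
Let $v$ be the port of the updated dart. Before raising its weight, we do the following in every piece $P$ that contains it. Using the cone of $v$, we compute the column of $v$ and the distances from $v$ to all sites. For each site $z$, \cref{lem:envelope} then gives the cyclic interval $A(z)$ of \emph{affected} sources, whose paths to $z$ visit $v$. We discard every stored segment $(i,z)$ whose slab meets $A(z)$, and delete $z$ from the diagrams of that slab. The paths of the remaining stored segments stay shortest. We then raise the weight and refresh these pieces bottom-up, keeping their previous columns at hand.

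A segment will be stored only at a moment when it is not heavy. This limits the number of repairs.

\begin{lemma}\label{lem:discard}
An update discards $O(b)$ segments for each $P$ and $X$.
\end{lemma}
\begin{proof}
For each $z$, at most two slabs meet $A(z)$ without being contained in it, and $O(1)$ segments of $z$ are not clear. These account for $O(N)$ segments.

Fix a slab $i$, and let $Z$ be the set of its other discarded segments. Their paths from both anchors visit $v$, so $d(a_i,z)-d(a_i',z)=d(a_i,v)-d(a_i',v)$ for all of them. Consider the refresh in which the last member of $Z$ was stored. The paths of a segment do not change while it is stored, so all of $Z$ belonged to one group at that time. This group was not heavy, and hence $|Z|<s$. There are $O(N/s+1)$ slabs, which gives $O(N+s)$ segments.
\end{proof}

\subsection{Refreshing a Piece}\label{sec:refresh}

When $P$ is refreshed, the base DDGs and columns of its children are up to date. We proceed as follows.
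\begin{enumerate}
\item Search from each anchor on the DDGs of the two children. This gives the distances, tags and parents of all sites for all anchors. Form the groups using \cref{lem:order}.
\item Choose greedily a set of $\Ot(N/s)$ sites that meets every heavy group of every slab, and compute their columns by reverse searches. Each heavy group $g$ now has a representative $y_g$, and its segments are given by~\eqref{eq:infer}.
\item Let $U_i$ be the set of sites $z$ for which $(i,z)$ is neither heavy nor stored. Compute these \emph{missing} segments as described below, and then store them.
\item Assemble the columns of all sites.
\end{enumerate}

It remains to describe the third step. Within slab $i$ we handle the sources by bisection. When we reach the middle source $x$ of an interval $[x_1,x_2]$, we already know the distances, tags and parents of all $z\in U_i$ for $x_1$ and $x_2$. We give each $z\in U_i$ an initial label for $x$, which is $0$ if $z=x$, and otherwise is the best of the candidates below. Then we run \cref{lem:vd}(b) on $U_i$. Every candidate has the form $d(x,k)+d_Q(k,z)$ for a child $Q$ and a port $k\in\partial Q\setminus\{z\}$, and is recorded together with $k$ and $Q$.

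\para{Candidates with a heavy parent.}
For each heavy group $g$ of slab $i$ and each child $Q$, build a Voronoi diagram over the base DDG of $Q$. Its sites are the members $k$ of $g$ in $\partial Q$, with weights $d(a_i,k)-d(a_i,y_g)$. Query these diagrams at each $z\in U_i$, and let $c_g(z)$ be the smallest answer. By~\eqref{eq:infer}, the best candidate in $g$ is $d(x,y_g)+c_g(z)$ for every $x$ in the slab. For each $z\in U_i$ we build the lower envelope of these $O(N/s)$ shifted columns, and evaluate it at each $x$.

\para{Candidates with a stored parent.}
This part is skipped at the start of a phase, when nothing is stored. Otherwise we tile both children. A tile $I\times I'$ of $Q$ with $z\in I'$ provides one candidate for $(x,z)$, in $\Ot(1)$ time, as follows.
\begin{itemize}
\item If the tile is old, with snapshot $j$, we query $\VD(i,x,Q,j)$ with $z$ and $I$.
\item If the tile is flat, write its entries as $d_Q(k,z)=\psi(k)+\varphi(z)$. Once per refresh we build the lower envelope of the functions $x\mapsto d(x,k)+\psi(k)$ for $k\in I$, each restricted to $X\setminus A(k)$. On this cyclic interval the distances to $k$ have not changed, so we can apply \cref{lem:envelope} to the columns from before the update. The candidate is the value of this envelope at $x$, plus $\varphi(z)$.
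\end{itemize}
If $(i,k)$ is stored and $x$ is in slab $i$, then $x\notin A(k)$. So in both cases the candidate is at least as good as every stored $k\in I$.

We cannot afford to examine all tiles of $z$ for every $x$. If $[x_1,x_2]$ is not clear for $z$, we do examine all of them, in both children. If it is clear, then the last arcs from $x_1$ and $x_2$ lie in the same child $Q$. Let $k_1,k_2$ be the two parents, and let the \emph{range} be the set of ports of $\partial Q\setminus\{z\}$ between $k_1$ and $k_2$, inclusive, in the order $\prec_z$ of the piece $Q$. We examine only the tiles of $z$ whose rows meet the range. On each hole of $Q$, the order $\prec_z$ is a rotation of the list of the hole. The range is therefore a union of $\Ot(1)$ intervals, which we find by binary search with \cref{lem:order}.

\para{Correctness.}
Consider two sources whose paths to $z$ end in the same child $Q$. Either they have the same parent, or their merge vertex is that of their parents in $Q$, and is entered by the same two edges. So the map from sources to parents preserves $\prec_z$. By \cref{obs:clear}, if $[x_1,x_2]$ is clear then the parent of $z$ for $x$ lies in the range.

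It follows that the initial label of $z$ is exact whenever its parent is outside $U_i$. Indeed, such a parent is heavy or stored, and in the latter case its tile is examined. No label is too small, since each is the length of a walk. On the path from $x$ to any $z\in U_i$, the maximal suffix of sites in $U_i$ thus starts at a site with an exact label. The search on $U_i$ therefore computes $d(x,z)$. By uniqueness of shortest paths it also finds the true parent, from which we get the tag.

\para{Running time.}
We first count the examined tiles. Fix $z$ and a depth of the bisection, and consider the intervals at this depth in all slabs $i$ with $z\in U_i$. Say there are $h$ of them. They have disjoint interiors, so at most two are not clear, and each of those examines the $\ell(z)$ tiles of $z$ in the two children. Since parents preserve $\prec_z$, two ranges of clear intervals can share only an endpoint of both. On each hole, the tiles of $z$ are disjoint intervals as well. So there are $\Ot(h+\ell(z))$ incidences between ranges and tiles. Summing over $z$ and over the depths gives $\Ot(1)$ per missing entry plus $\Ot(\Lambda)$, where $\Lambda$ is the sum of $\Lambda(Q)$ over the two children.

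The tilings and the envelopes of the flat tiles also take $\Ot(\Lambda)$ time. The heavy candidates take $\Ot(N)$ time per slab, $\Ot(N/s)$ per missing segment, and $\Ot(1)$ per missing entry. Steps 1, 2 and 4, and finding the segments to discard, take $\Ot(N(N/s+1))$ time. In total, a refresh takes $\Ot(N(N/s+1)+\Lambda)$ time, plus $\Ot(\sigma+N/s)=\Ot(s)$ for each newly stored segment of size $\sigma$.

\begin{proof}[Proof of \cref{lem:base}]
Each segment that we store is either discarded or still stored when its phase ends. By \cref{lem:discard}, the discarded ones cost $\Ot(bs)$ per update. The others are distinct segments, so they cost $\Ot(N^2)$ for each piece, and $\Ot(r)$ per phase. The snapshots and the rest of the initial refreshes also cost $\Ot(r)$ per phase. An update refreshes $O(\log n)$ pieces, at a further cost of $\Ot(b^2/s)$ plus the tilings. There are at most $1+m/s$ phases, so by \cref{lem:tiling} the total time is
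\[\Ot\bigl((1+m/s)\cdot r+m\cdot(bs+b^2/s)+s\cdot(r+mb)\bigr)=\Ot(r^{5/4}+m\cdot r^{3/4}).\]
The snapshots, and the segments and columns created in one phase, occupy $\Ot(r)$ space. Each tiling occupies $\Ot(r)$ space and is dropped after its refresh.
\end{proof}

\section{The Dynamic Oracle}\label{sec:oracle}

We now prove \cref{thm:tradeoff}. What is missing are the darts updated in the current phase of a region, which the base weights treat as infinite. There are at most $s$ of them, and we call their ports \emph{hubs}. Let $d_P$ now denote distances under the true weights, and $d^0_P$ those under the base weights.

\para{Restoring the recent updates.}
The base weights are never smaller than the true ones, and they agree with them on every path that avoids the hubs. Hence, for $x,y\in\partial P$,
\[d_P(x,y)=\min\Bigl\{d_P^0(x,y),\ \min_{\text{hubs }h\in P}\bigl(d_P(x,h)+d_P(h,y)\bigr)\Bigr\}.\]
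We keep the true DDGs of all pieces in the region available. At the start of a phase they are the base DDGs. After an update we process bottom-up the pieces $P$ that contain the updated dart. The true DDGs of the proper descendants of $P$ are then available. So we can use cones to compute the distances between each hub in $P$ and $\partial P$, in both directions, and to build the columns of the hubs.

For each $y\in\partial P$ and each hole, the inner minimum above is a lower envelope of at most $s$ shifted columns. We build it by \cref{lem:envelope}. An entry of the true DDG and its tag can then be read in $\Ot(1)$ time from one base entry and one envelope. Finally, \cref{lem:monge}(a) makes the DDG available. All this takes $\Ot(sb)=\Ot(r^{3/4})$ time per update.

\para{Queries.}
Given two nodes, take the cone of each in its own region, the darts of the two leaves containing them, and the true DDGs of all regions. This collection contains a set of pieces that partitions the nodes of $G$ and includes those two leaves. So it contains a path of the right length between the two nodes, and no shorter one. It has $\Ot(n/\sqrt r)$ ports, and the search of \cref{lem:vd}(b) takes $\Ot(n/\sqrt r)$ time. The distance is infinite exactly when the first coordinate of the answer is positive. Otherwise it is the second coordinate.

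\para{Running time.}
Each update belongs to one of the $\Ot(n/r)$ regions. Summing \cref{lem:base} over the regions gives $\Ot(n)$ space and $\Ot(n\cdot r^{1/4}+m\cdot r^{3/4})$ total time. This proves \cref{thm:tradeoff}, and $r=n^{4/5}$ gives \cref{thm:main}.

\end{document}
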